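\documentclass[reqno,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{rmk}[theorem]{Remarks}

\def\R{\mathbb{R}}
\def\M{\mathsf{M}}
\def\Mh{\hat{\mathsf{M}}}
\def\W{\mathcal{W}}
\def\L{\mathcal{L}}
\def\Ric{{\rm{Rc}}}
\def\Rm{{\rm{Rm}}}
\def\vol{{\rm{vol}}}
\def\dv{{\rm{div}}\,}

\begin{document}

\title[Pseudolocality and Strong Uniqueness]{Perelman's Entropy without Curvature Bounds and Applications to Pseudolocality and Strong Uniqueness for the Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Perelman's differential Harnack inequality and the monotonicity of his $\mu$-functional for every complete Ricci flow, with no assumption on the curvature. We prove his pseudolocality theorem for every Ricci flow in which the given ball stays relatively compact. It follows that a complete Ricci flow starting from a manifold of bounded geometry coincides with Shi's solution, and is analytic in time, for as long as that solution exists. In particular, a complete Ricci flow starting from Euclidean space is static in every dimension, which answers a question of B.-L. Chen. We also show that every complete shrinking breather is a gradient soliton.
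\end{abstract}
\maketitle

\section{\bf Introduction}

This paper removes the hypothesis of bounded curvature from G.~Perelman's entropy estimates for the Ricci flow
\begin{align}\label{RF}
\partial_t g=-2\Ric(g),\qquad g(0)=g_0,
\end{align}
and uses them to prove uniqueness in the class of all complete solutions. A solution is called complete if each metric $g(t)$ is complete. Nothing else is assumed about its behaviour at infinity.

Let $g_0$ be complete with bounded curvature. W.-X.~Shi \cite{Shi89} constructs a complete solution of \eqref{RF} with bounded curvature, and B.-L.~Chen and X.-P.~Zhu \cite{CZ06} show that it is the only one. We write $\bar g(t)$, $t\in[0,T(g_0))$, for the maximal such solution, whose curvature is bounded on compact time intervals. It is analytic in time, by B.~Kotschwar \cite{Kot15}. Y.~Shao \cite{Shao15} proves joint analyticity in time and space for the Ricci-DeTurck flow, by a technique designed for uniformly regular Riemannian manifolds. In the absence of boundary these are the manifolds of bounded geometry, see \cite{DSS16}.

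All these results concern solutions that are assumed to obey global bounds. For the heat equation some such assumption is necessary: Tychonoff's solution on $\R^n$ violates both uniqueness and analyticity in time. Our first result says that for the Ricci flow completeness is enough.

\begin{theorem}\label{T1}
Suppose that $(\M,g_0)$ is complete, with bounded curvature and positive injectivity radius. Then every complete solution $g(t)$, $t\in[0,T]$, of \eqref{RF} satisfies
\begin{align*}
g(t)=\bar g(t),\qquad t\in[0,T]\cap[0,T(g_0)).
\end{align*}
In particular, for every $n$, a complete Ricci flow starting from Euclidean $\R^n$ is static.
\end{theorem}

B.-L.~Chen \cite{Chen09} calls this property \emph{strong uniqueness}. He proves it for three-manifolds of bounded nonnegative curvature and asks whether it holds on $\R^n$ for $n\geq4$. His method rests on pinching estimates that are special to dimension three, see also \cite{CXZ13,ST22}. On surfaces, uniqueness is established in full generality by P.~Topping \cite{Top15}. The results in higher dimensions known to me all restrict the solution. B.~Kotschwar \cite{Kot14} allows a controlled growth of the curvature, M.-C.~Lee \cite{Lee25} assumes $|\Rm|\leq C/t$, and L.~Cheng and Y.~Zhang \cite{CZ23} answer Chen's question for solutions satisfying an additional space-time condition, which they call $\L$-completeness.

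The missing ingredient has been pseudolocality. Perelman \cite[Theorem~10.1]{Per02} proves it on closed manifolds, and A.~Chau, L.-F.~Tam and C.~Yu \cite{CTY11} prove it for complete solutions of bounded curvature, see also \cite{KL08}. We show that no global hypothesis is needed. Below, $c_n$ is the Euclidean isoperimetric constant.

\begin{theorem}\label{T2}
For all $n\geq2$ and $\alpha>0$ there exist $\delta,\varepsilon>0$ with the following property. Let $g(t)$, $t\in[0,T]$, be a Ricci flow on an $n$-manifold $\M$, not necessarily complete, such that $B_t(x_0,r)$ is relatively compact for each $t$. Suppose that at time $0$
\begin{align*}
R\geq-r^{-2}\ \text{ on }B_0(x_0,r),\qquad |\partial\Omega|^n\geq(1-\delta)c_n|\Omega|^{n-1}
\end{align*}
for all smooth domains $\Omega\Subset B_0(x_0,r)$. Then
\begin{align}\label{PL}
|\Rm|(x,t)\leq\frac{\alpha}{t}+\frac1{(\varepsilon r)^2}\quad\text{ if }\ 0<t\leq\min\{T,(\varepsilon r)^2\},\ \ d_t(x,x_0)\leq\varepsilon r .
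\end{align}
\end{theorem}

Theorem~\ref{T2} comes from a local form of the monotonicity of Perelman's entropy. For $\tau>0$ and an open set $\Omega\subset\M$, put
\begin{align*}
\W(g,y,\tau)&:=\int\Big[\tau(4|\nabla y|^2+Ry^2)-y^2\log y^2-\Big(n+\frac n2\log(4\pi\tau)\Big)y^2\Big],\\
\mu(\Omega,g,\tau)&:=\inf\{\W(g,y,\tau): y\text{ Lipschitz with compact support in }\Omega,\ \|y\|_2=1\}.
\end{align*}
For a positive function $u=e^{-f}$, Perelman's Harnack expression is
\begin{align*}
v[u,\tau]:=\Big[\tau(2\Delta f-|\nabla f|^2+R)+f-\frac n2\log(4\pi\tau)-n\Big]u .
\end{align*}
On a complete flow the errors in our local estimates tend to zero as the radius tends to infinity, and we recover Perelman's inequalities exactly.

\begin{theorem}\label{T3}
Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow with minimal heat kernel $K$. Then for $0\leq s<t\leq T$, $x\in\M$ and $\sigma>0$,
\begin{itemize}
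\item[(a)] $\mu(\M,g(t),\sigma)\geq\mu(\M,g(s),\sigma+t-s)$;
\item[(b)] $u:=K(x,t;\cdot,s)$ has integral one and satisfies $v[u,t-s]\leq0$.
\end{itemize}
\end{theorem}

Under a curvature bound this is contained in \cite{Per02,CTY11}, and the corresponding local theory is due to B.~Wang \cite{Wang18,Wang20}. Y.~Li and B.~Wang \cite{LW20} dispense with the curvature bound for flows generated by gradient shrinking solitons, where the soliton potential supplies good cut-off functions. The conservation of mass in (b) is a result of K.~Kuwada and R.~Philipowski \cite{KP11}.

The difficulty in the general case is the following. Away from its base point, the distance function $d$ is only known to satisfy $|\nabla d|\leq1$ and $(\partial_t-\Delta)d\geq-C$. A cut-off function $\varphi$ made from $d$ contributes the term $\int v\,(\partial_t-\Delta)\varphi$ to the entropy formula, and a one-sided bound controls this term only if one already knows that $v\leq0$. Instead of cutting off, we add to the conjugate heat equation an absorbing potential $V$, an increasing function of $d$ that becomes very large near the edge of a ball. If $R$ is replaced by $R+V$ in the Harnack expression, then the derivatives of $V$ enter Perelman's identity only through $(\partial_t-\Delta)V$, and the available bound has the right sign. The absorption then pays for every error, including those caused by replacing the flow outside the ball by an arbitrary family of metrics on a closed manifold. Potentials with a one-sided bound on the Laplacian appear already in the Harnack estimates of P.~Li and S.-T.~Yau \cite{LY86} for a fixed metric.

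Section~2 collects standard facts about distance functions and the functional $\mu$. In Section~3 we construct the potential, derive the local monotonicity formula and prove Theorem~\ref{T3}. Sections~4 and~5 contain the proofs of Theorems~\ref{T2} and~\ref{T1}. In Section~6 we extend two further theorems of Perelman, on non-collapsing and on shrinking breathers, to all complete flows.

{\textbf{Assumptions on manifolds:}}
$\M$ is a connected smooth manifold without boundary, of dimension $n\geq2$. A Ricci flow on $[0,T]$ is smooth on $\M\times[0,T]$. It is assumed to be complete only where this is stated.

{\textbf{Notations:}}
$R$ is the scalar curvature, and $d_t$ and $B_t$ are the distance and the open balls of $g(t)$. Once a base point $x_0$ is fixed, $d(x,t):=d_t(x,x_0)$. Spatial integrals are taken with respect to the volume measure at the time in question. The letter $C$ denotes constants depending only on $n$, unless stated otherwise.

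We put $\Box:=\partial_t-\Delta$. For Lipschitz functions $\psi,\zeta$ we set, at almost every time,
\begin{align*}
\langle\Box\psi,\zeta\rangle:=\int(\zeta\,\partial_t\psi+\nabla\psi\cdot\nabla\zeta).
\end{align*}
An inequality $\Box\psi\geq G$ holds \emph{weakly} on an open set if, at almost every time, $\langle\Box\psi,\zeta\rangle\geq\int G\zeta$ for all Lipschitz $\zeta\geq0$ with compact support in that set.

The minimal heat kernel $K(x,t;y,s)$ is the increasing limit of the Dirichlet kernels $K_\Omega$ of $\Box$ on smooth domains $\Omega\Subset\M$. As a function of $(y,s)$ it is a positive solution of the conjugate heat equation $-\partial_su=\Delta u-Ru$, with spatial integral at most one.

\section{\bf Distance Functions and Logarithmic Sobolev Constants}

The statements in this section are known. We record them in the local form needed later.

\begin{lem}\label{proper}
Suppose that $B_t(x_0,r)\Subset\M$ for each $t\in[0,T]$, and let $r'<r$. Then $\{d\leq r'\}$ is a compact subset of $\M\times[0,T]$, and $\min\{d,r'\}$ is Lipschitz.
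\end{lem}
\begin{proof}
Exhaust $\M$ by open sets $\Omega_j\Subset\M$ containing $x_0$. The functions $t\mapsto\min\{r,d_t(x_0,\M\setminus\Omega_j)\}$ are continuous and increase to $r$. By Dini's theorem, one of them exceeds $r'$ on $[0,T]$. For this $j$ and all $t$, every curve from $x_0$ of $g(t)$-length at most $r'$ stays in $\Omega_j$, where $|\partial_tg|$ is bounded. Both assertions follow.
\end{proof}

\begin{lem}[{\cite[Lemma~8.3]{Per02}}]\label{dist}
In the situation of Lemma~\ref{proper}, the following hold at a time $t$ and at points with $d<r$.
\begin{itemize}
\item[(a)] If $\Ric\leq(n-1)k$ on $B_t(x_0,r_0)$, then $\Box d\geq-(n-1)(\frac23kr_0+r_0^{-1})$ weakly where $d>r_0$.
\item[(b)] If $k>0$ and $\Ric\leq(n-1)k$ on $B_t(x_0,d(x,t))$, then $\partial_td(x,t)\geq-4(n-1)\sqrt k$ whenever this derivative exists.
\end{itemize}
\end{lem}
The proof uses only the second variation along minimizing geodesics from $x_0$, and these exist in $B_t(x_0,r)$. It gives (a) pointwise off the cut locus. The weak form follows because the singular part of $\Delta d$ is nonpositive.

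The functional $\mu$ decreases when $\Omega$ increases, and $\mu(\Omega,\lambda g,\lambda\tau)=\mu(\Omega,g,\tau)$ for $\lambda>0$.

\begin{lem}\label{LSI}
\begin{itemize}
\item[(a)] Under the assumptions at time $0$ in Theorem~\ref{T2},
\begin{align*}
\mu(B_0(x_0,r),g(0),\tau)\geq\log(1-\delta)-\tau r^{-2}.
\end{align*}
\item[(b)] If $B:=B(x,r)\Subset\M$ and $|\Rm|\leq4r^{-2}$ on $B$, then $\vol(B)\geq C^{-1}e^{\mu(B,g,r^2)}r^n$.
\item[(c)] Suppose that $R\geq-k$ and that $\|\psi\|_{n/(n-1)}\leq C_S(\|\nabla\psi\|_1+\|\psi\|_1)$ for all compactly supported Lipschitz $\psi$. Then, for $\|y\|_2=1$ and $\tau\leq\tau_0$,
\begin{align*}
\W(g,y,\tau)\geq2\tau\|\nabla y\|_2^2-C(n,C_S,k,\tau_0).
\end{align*}
This remains true if $R$ is replaced by any function bounded below by $-k$.
\end{itemize}
\end{lem}
\begin{proof}
(a) The Euclidean symmetrization $y^*$ of $|y|$ satisfies $\|\nabla y\|_2^2\geq(1-\delta)^{2/n}\|\nabla y^*\|_2^2$. Apply the Euclidean logarithmic Sobolev inequality to $y^*$ with parameter $(1-\delta)^{2/n}\tau$.

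(b) Let $r=1$, and let $y$ be a normalized radial cut-off function which is constant on $B(x,1/2)$. Volume comparison gives $\|\nabla y\|_2\leq C$, and Jensen's inequality gives $-\int y^2\log y^2\leq\log\vol(B)$.

(c) By Jensen's inequality, $\int y^2\log y^2\leq n\log\|y^2\|_{n/(n-1)}\leq n\log(C_S(2\|\nabla y\|_2+1))$. The sum of the last expression and $\frac n2\log\tau$ is at most $2\tau\|\nabla y\|_2^2+C(n,C_S,\tau_0)$.
\end{proof}

\begin{lem}\label{cut}
Let $\varphi$ be Lipschitz with values in $[0,1]$ and compact support in $\Omega$. Let $u>0$ be $C^2$ near this support, with integral at most one over it, and suppose that $m:=\int\varphi^2u>0$. Then
\begin{align*}
\int\varphi^2v[u,\tau]\geq m\,\mu(\Omega,g,\tau)-(1-m)-4\tau\|\nabla\varphi\|_\infty^2 .
\end{align*}
\end{lem}
\begin{proof}
Since $(2\Delta f-|\nabla f|^2)u=-4\sqrt u\,\Delta\sqrt u$, integration by parts shows that, with $y:=\varphi\sqrt u$,
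\begin{align*}
\int\varphi^2v[u,\tau]=\W(g,y,\tau)+\int u\,\varphi^2\log\varphi^2-4\tau\int|\nabla\varphi|^2u .
\end{align*}
Now use $\W(g,y,\tau)=m\W(g,y/\sqrt m,\tau)-m\log m$, $m\leq1$, and $\varphi^2\log\varphi^2\geq\varphi^2-1$.
\end{proof}

\section{\bf The Absorbing Potential}

Throughout this section, $g(t)$, $t\in[0,T]$, is a Ricci flow, and $x_0\in\M$, $r>0$ and $a\geq1$ satisfy
\begin{itemize}
\item[(H1)] $B_t(x_0,r)\Subset\M$ for each $t\in[0,T]$;
\item[(H2)] $\Ric\leq(n-1)a/t$ on $B_t(x_0,\sqrt t)$ for each $t\in(0,T]$;
\item[(H3)] $a^2T\leq c_0r^2$.
\end{itemize}
Here $c_0=c_0(n)\leq(32n)^{-2}$ is a small constant, which is fixed in the proof of Theorem~\ref{local}. By Lemma~\ref{proper}, a complete flow satisfies (H1)--(H3) at any base point, with some $a$ and all large $r$. We normalize $r=1$ by parabolic scaling.

\subsection{\bf Definition and Basic Properties}
Apply Lemma~\ref{dist}(a) with $r_0=\sqrt t$, and again with $r_0=1/8$. We obtain
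\begin{align*}
\Box d\geq-b(t),\qquad b(t):=\min\{2na/\sqrt t,\,b_0\},
\end{align*}
weakly on $\{1/8<d<7/8\}$, where $b_0$ is a finite constant depending on the flow. Put
\begin{align*}
\rho(x,t):=d(x,t)+\int_0^tb(s)\,ds .
\end{align*}
Then $d\leq\rho\leq d+1/8$ by (H3), and $\Box\rho\geq0$ weakly on the same set. The only purpose of $b_0$ is to make $\rho$ Lipschitz in time. Let $\vartheta\in C^2(\R)$ be nondecreasing, and constant on each of $(-\infty,3/8]$ and $[3/4,\infty)$. Testing with $\vartheta'(\rho)\zeta$ and using $|\nabla\rho|=1$ almost everywhere, we find
\begin{align}\label{chain}
\Box\,\vartheta(\rho)\geq-\vartheta''(\rho)\quad\text{ weakly.}
\end{align}

Next we pass to a closed manifold. By Lemma~\ref{proper}, the projection of $\{d\leq7/8\}$ to $\M$ lies in the interior of a compact connected smooth domain. Let $\Mh$ be the double of this domain, or $\Mh:=\M$ if $\M$ is compact. Choose a smooth family of metrics on $\Mh$ which agrees with $g(t)$ near that projection, and denote it again by $g(t)$. We put
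\begin{align*}
S:=-\tfrac12\partial_tg,\qquad H:={\rm tr}\,S .
\end{align*}
Thus $S=\Ric$ and $H=R$ near $\{d\leq7/8\}$. The functions $\vartheta(\rho)$ extend to $\Mh$ by constants, and \eqref{chain} persists. We write $\hat C$ for constants that may depend on the chosen family on $\Mh$, but on nothing else. We have no control over their size.

\begin{lem}\label{potential}
For each $\Lambda\geq1$ there is a Lipschitz function $V:\Mh\times[0,T]\to[0,\Lambda]$ such that
\begin{itemize}
\item[(V1)] $V=0$ on $\{\rho\leq1/2\}$, and $V=\Lambda$ outside $\{\rho<3/4\}$;
\item[(V2)] $|\nabla V|^2\leq V(V^2+C)$;
\item[(V3)] $\Box V\geq-\frac12V^2-C$ weakly.
\end{itemize}
The constant $C$ does not depend on $\Lambda$.
\end{lem}
\begin{proof}
For $s<3/4$ let $z(s):=(s-\frac12)_+/(\frac34-s)$, so that $z'=4(1+z)^2$ for $s>1/2$. Choose a smooth, concave, nondecreasing function $\Theta$ on $[0,\infty)$ with $\Theta(y)=y$ for $y\leq\Lambda/2$ and $\Theta(y)=\Lambda$ for $y\geq2\Lambda$. Let $\vartheta:=\Theta(z^4)$ for $s<3/4$, and $\vartheta:=\Lambda$ otherwise. This function is $C^2$, and it is constant where $z^4\geq2\Lambda$. Where $0<z^4\leq2\Lambda$ we have $\vartheta\geq z^4/2$, and hence
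\begin{align*}
\max\{\vartheta'',(\vartheta')^2/\vartheta\}\leq C(1+z)^6\leq z^8/8+C\leq\vartheta^2/2+C .
\end{align*}
Put $V:=\vartheta(\rho)$ and use \eqref{chain}.
\end{proof}

We also fix a smooth nonincreasing function $\eta$ with $\eta=1$ on $(-\infty,3/8]$ and $\eta=0$ on $[1/2,\infty)$, and set $\varphi:=\eta(\rho)$. By \eqref{chain} applied to $1-\eta^2$,
\begin{align}\label{phi}
\varphi=1\text{ on }\{d\leq1/4\},\qquad V\varphi=0,\qquad|\nabla\varphi|\leq C,\qquad\Box\varphi^2\leq C\ \text{ weakly}.
\end{align}

\subsection{\bf Evolution Identities}
Let $\sigma\in(0,1]$, and let $u_T$ be a smooth positive function on $(\Mh,g(T))$ with integral one. We solve
\begin{align}\label{absorb}
-\partial_tu=\Delta u-(H+V)u\quad\text{on }\Mh\times[0,T],\qquad u(\cdot,T)=u_T .
\end{align}
By Schauder theory and the maximum principle, $u$ is positive and of class $C^{2,1}$. Since the volume measure evolves with rate $-H$, every Lipschitz function $\psi$ satisfies
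\begin{align}\label{dual}
\frac d{dt}\int\psi u=\langle\Box\psi,u\rangle+\int V\psi u .
\end{align}
In particular $\int u\leq1$ at all times. We put $f:=-\log u$, $\tau:=\sigma+T-t$, and
\begin{align*}
P&:=2\Delta f-|\nabla f|^2+H+V,\\
v&:=\Big[\tau P+f-\frac n2\log(4\pi\tau)-n\Big]u,\qquad F(t):=\int(|\nabla f|^2+H)u .
\end{align*}
On $\{\rho\leq1/2\}$ the function $u$ solves the conjugate heat equation of the original flow, and $v=v[u,\tau]$.

The failure of the Ricci flow equation on $\Mh$ is measured by
\begin{align*}
E:=2|S|^2-\Box H-2(2\dv S-\nabla H)\cdot\nabla f+2(S-\Ric)(\nabla f,\nabla f),
\end{align*}
which up to signs is the quantity introduced by R.~M\"uller \cite{Mul10}. It vanishes on $\{d\leq7/8\}$, by the evolution equation for $R$ and the contracted Bianchi identity. Elsewhere $V=\Lambda$. Therefore
\begin{align}\label{E}
|E|\leq\hat C\Lambda^{-1}V(1+|\nabla f|^2).
\end{align}

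\begin{lem}\label{ident}
We have
\begin{align}\label{Fid}
F(0)-F(T)=\int_0^T\!\!\int\big[-2|S+\nabla^2f|^2+E-V(|\nabla f|^2+H)+2\nabla V\cdot\nabla f\big]u\,dt .
\end{align}
If $h$ solves $(\Box+V)h=0$ on $\Mh\times[s,T]$ and $h(\cdot,s)$ is smooth, then
\begin{align}\label{vid}
\int hv\,\Big|_{t=s}-\int hv\,\Big|_{t=T}
&=\int_s^T\!\!\int\Big[-2\tau\Big|S+\nabla^2f-\frac g{2\tau}\Big|^2+2V+\tau E\Big]hu\,dt\\
\notag&\quad-\int_s^T\tau\langle\Box V,hu\rangle\,dt .
\end{align}
\end{lem}
\begin{proof}
(i) Suppose first that $V$ is an arbitrary smooth function. Put $U:=H+V$ and $\L:=\partial_\tau-\Delta+2\nabla f\cdot\nabla$. For smooth functions $h$ and $q$, equation \eqref{absorb} gives
\begin{align}\label{hq}
\frac d{d\tau}\int hqu=\int\big[h\L q-q(\Box+V)h\big]u .
\end{align}
We have $\partial_\tau g=2S$ and $\partial_\tau f=\Delta f-|\nabla f|^2+U$. Bochner's formula and the variation formula for the Laplacian yield
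\begin{align*}
\L f&=|\nabla f|^2+U,\\
\L|\nabla f|^2&=-2|\nabla^2f|^2-2(S+\Ric)(\nabla f,\nabla f)+2\nabla f\cdot\nabla U,\\
\L\Delta f&=-2|\nabla^2f|^2-2\langle S,\nabla^2f\rangle-2\Ric(\nabla f,\nabla f)-(2\dv S-\nabla H)\cdot\nabla f+\Delta U,\\
\L U&=\partial_\tau U-\Delta U+2\nabla f\cdot\nabla U .
\end{align*}
In $\L P$ the terms $\nabla f\cdot\nabla U$ cancel, and the other derivatives of $U$ combine to $\partial_\tau U+\Delta U=-\Box U$. Hence
\begin{align}
\label{LP}\L P&=-2|S+\nabla^2f|^2+E-\Box V,\\
\label{Lv}\L(v/u)&=-2\tau\Big|S+\nabla^2f-\frac g{2\tau}\Big|^2+2V+\tau E-\tau\Box V .
\end{align}
Now \eqref{vid} follows from \eqref{hq} and \eqref{Lv}. Next, $F=\int Pu-\int Vu$. By \eqref{hq} with $h=1$, \eqref{LP} and \eqref{dual},
\begin{align*}
\frac{dF}{d\tau}=\int\big[-2|S+\nabla^2f|^2+E-V(2\Delta f-|\nabla f|^2+H)\big]u .
\end{align*}
Integrating the term $V\Delta f\,u$ by parts gives \eqref{Fid}.

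(ii) For Lipschitz $V$, choose smooth $V_i\to V$ uniformly, whose first derivatives in space and time are uniformly bounded and converge almost everywhere. Let $u_i$ and $h_i$ be the corresponding solutions with the same data. By the Schauder estimates they converge to $u$ and $h$ in $C^{2,1}$. Every term in \eqref{Fid} and \eqref{vid} passes to the limit.
\end{proof}

The computation of \eqref{Lv} is pointwise. For a positive solution $u=e^{-f}$ of the conjugate heat equation on a Ricci flow it is Perelman's identity
\begin{align}\label{Per}
(-\partial_t-\Delta+R)\,v[u,\tau]=-D,\qquad D:=2\tau\Big|\Ric+\nabla^2f-\frac g{2\tau}\Big|^2u .
\end{align}

\subsection{\bf The Basic Estimate}
We measure the terminal value by
\begin{align*}
I:=\int\frac{|\nabla u_T|^2}{u_T},\qquad J:=\int V(\cdot,T)u_T .
\end{align*}
In the next estimate the uncontrolled constant $\hat C$ appears only with the factor $1/\Lambda$.

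\begin{prop}\label{basic}
Let $s\in[0,T)$, and let $h$ solve $(\Box+V)h=0$ on $\Mh\times[s,T]$ with a continuous initial value $0\leq h(\cdot,s)\leq1$. If $\Lambda\geq\hat C$, then
\begin{align*}
\int hv\,\Big|_{t=s}\leq\int hv\,\Big|_{t=T}+C(T+J)+\frac{\hat C}{\Lambda}(1+I+J).
\end{align*}
\end{prop}
\begin{proof}
(i) By \eqref{dual} and (V3), $\frac d{dt}\int Vu\geq\frac12\int V^2u-C$. Since $V\geq0$, it follows that
\begin{align}\label{V2}
\int_0^T\!\!\int(1+V^2)u\,dt\leq2J+CT .
\end{align}

(ii) For large $\Lambda$, \eqref{E} gives $|E|\leq\frac14V(1+|\nabla f|^2)$. By (V2),
\begin{align*}
2\nabla V\cdot\nabla f\leq\tfrac12V|\nabla f|^2+2(V^2+C).
\end{align*}
Moreover $|H|\leq\hat C$, so that $F(0)\geq-\hat C$ and $F(T)\leq I+\hat C$. Inserting these bounds in \eqref{Fid}, we get
\begin{align*}
\frac14\int_0^T\!\!\int V|\nabla f|^2u\,dt\leq I+\hat C+\hat C\int_0^T\!\!\int(1+V^2)u\,dt\leq\hat C(1+I+J).
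\end{align*}
A second use of \eqref{E} now shows that
\begin{align}\label{Eint}
\int_0^T\!\!\int|E|u\,dt\leq\frac{\hat C}\Lambda(1+I+J).
\end{align}

(iii) By the maximum principle, $0\leq h\leq1$, and by uniform approximation we may assume that $h(\cdot,s)$ is smooth. Since $\tau\leq2$, (V3) bounds the right side of \eqref{vid} by $\int_0^T\!\int[C(1+V^2)+2|E|]u\,dt$. The assertion follows from \eqref{V2} and \eqref{Eint}.
\end{proof}

\subsection{\bf Monotonicity and the Harnack Inequality}
We apply Proposition~\ref{basic} to two choices of $u_T$. The first is a minimizer of the entropy. This choice follows B.~Wang \cite{Wang18}, who proves an estimate of the following kind for complete flows of bounded curvature.

\begin{theorem}\label{local}
Suppose that {\rm(H1)--(H3)} hold and that $0<\sigma\leq r^2$. Then
\begin{align*}
\mu(B_T(x_0,r/8),g(T),\sigma)\geq\mu(B_0(x_0,r),g(0),\sigma+T)-C\,\frac{\sigma+T}{r^2}.
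\end{align*}
\end{theorem}
\begin{proof}
Let $r=1$, and denote the two values of $\mu$ by $\mu_T$ and $\mu_0$. Choose $\chi\in C^\infty(\Mh,[0,1])$ with $\chi=0$ on $B_T(x_0,1/8)$ and $\chi=1$ outside $B_T(x_0,1/4)$. Then $V(\cdot,T)\leq\Lambda\chi$. Let $\hat\W$ be the functional $\W$ on $\Mh$ with $H$ in place of $R$, and minimize
\begin{align*}
\hat\W(g(T),y,\sigma)+\Lambda^2\int\chi y^2\quad\text{ subject to }\|y\|_2=1 .
\end{align*}
On a closed connected manifold this problem has a smooth positive minimizer $y$, see \cite{Rot81}. The minimum $\mu_\Lambda$ is at most $\mu_T$. Take $u_T:=y^2$. The Euler-Lagrange equation says that
\begin{align}\label{EL}
v(\cdot,T)=(\mu_\Lambda-\Lambda^2\chi+\sigma V)u_T\leq\mu_Tu_T .
\end{align}
Now let $\Lambda\to\infty$ with $\sigma$ fixed. By Lemma~\ref{LSI}(c) on $\Mh$, both $I$ and $\Lambda^2\int\chi u_T$ stay bounded. Hence $J\to0$ and $\int\varphi(\cdot,T)^2u_T\to1$. By \eqref{dual} and \eqref{phi},
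\begin{align*}
m:=\int\varphi^2u\,\Big|_{t=0}\geq1-CT-o(1).
\end{align*}
We fix $c_0$ so small that this forces $m\geq1/2$ for large $\Lambda$.

Let $h$ solve $(\Box+V)h=0$ with $h(\cdot,0)=\varphi(\cdot,0)^2$. By \eqref{dual}, $\int hu=m$ at all times. Lemma~\ref{cut}, Proposition~\ref{basic} and \eqref{EL} give
\begin{align*}
m\mu_0-(1-m)-C(\sigma+T)\leq\int\varphi^2v\,\Big|_{t=0}\leq m\mu_T+CT+o(1).
\end{align*}
Divide by $m$ and let $\Lambda\to\infty$.
\end{proof}

The second choice of $u_T$ is an approximate Dirac mass.

\begin{proof}[Proof of Theorem~\ref{T3}]
By restricting the time interval we may assume that $s=0$ and $t=T$. We take $x_0:=x$. Part (a) follows from Theorem~\ref{local} by letting $r\to\infty$. We prove (b) in three steps.

(i) Let $\varphi$ be the function \eqref{phi} for a large radius $r$, and let $\Omega\Subset\M$ contain its support at all times. In the original scale $\Box\varphi^2\leq Cr^{-2}$, so that
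\begin{align*}
\int\varphi^2K_\Omega(x_0,T;\cdot,t)\geq1-CTr^{-2},\qquad t\in[0,T).
\end{align*}
Hence $K(x_0,T;\cdot,t)$ has integral one.

(ii) Fix a large $r$ and rescale to $r=1$. Let $\psi\in C^\infty(\Mh)$ be equal to $d(\cdot,T)^2$ near $x_0$ and positive away from $x_0$. Take
\begin{align*}
\Lambda:=\sigma^{-2},\qquad u_T:=c_\sigma(4\pi\sigma)^{-n/2}e^{-\psi/4\sigma},
\end{align*}
where $c_\sigma$ normalizes the integral. As $\sigma\to0$ we have $c_\sigma\to1$ and $I=O(1/\sigma)$. Also $J\to0$, because $u_T$ is exponentially small away from $x_0$. At time $T$,
\begin{align*}
\frac vu=\frac{\Delta\psi}2-n+\frac{4\psi-|\nabla\psi|^2}{16\sigma}+\sigma(H+V)-\log c_\sigma .
\end{align*}
Near $x_0$ this is $O(\psi)+o(1)$, and elsewhere it is $O(1/\sigma)$. So $\int|v(\cdot,T)|\to0$. Taking the supremum over the initial values of $h$ in Proposition~\ref{basic}, we conclude that in the original scale
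\begin{align}\label{vplus}
\sup_{0\leq t<T}\int v_+(\cdot,t)\leq CTr^{-2}+o(1)\quad\text{ as }\sigma\to0 .
\end{align}

(iii) Choose $r_i\to\infty$, and then $\sigma_i\to0$ so fast that the left side of \eqref{vplus} tends to zero and the terminal values converge to the Dirac mass at $x_0$. The resulting functions $u_i$ solve the conjugate heat equation on the sets $\{d<r_i/4\}$, which exhaust $\M\times[0,T]$. They are positive, with integral at most one. By local parabolic estimates, a subsequence converges smoothly on compact subsets of $\M\times[0,T)$ to a solution $u$ with integral at most one.

The maximum principle on each $\Omega\Subset\M$ gives $u\geq K_\Omega(x_0,T;\cdot,\cdot)$. Hence $u\geq K(x_0,T;\cdot,\cdot)$, and equality holds by (i). The Harnack expressions of the $u_i$ therefore converge locally uniformly to $v[u,T-t]$, which is nonpositive by \eqref{vplus}.
\end{proof}

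As in \cite[Section~9]{Per02}, the Harnack inequality can be integrated along curves.

\begin{cor}\label{lower}
On a complete Ricci flow, let $\gamma:[0,t-s]\to\M$ be a piecewise smooth curve from $x$ to $y$. Then
\begin{align*}
K(x,t;y,s)\geq(4\pi(t-s))^{-n/2}\exp\Big(-\frac1{2\sqrt{t-s}}\int_0^{t-s}\sqrt\tau\,(R+|\gamma'|^2)\,d\tau\Big),
\end{align*}
where the integrand is evaluated at $(\gamma(\tau),t-\tau)$.
\end{cor}
\begin{proof}
Write $K(x,t;\cdot,t-\tau)=(4\pi\tau)^{-n/2}e^{-l}$. By the conjugate heat equation, Theorem~\ref{T3}(b) is equivalent to $2\partial_\tau l+|\nabla l|^2-R+l/\tau\leq0$. Hence $\frac d{d\tau}(2\sqrt\tau\,l)\leq\sqrt\tau(R+|\gamma'|^2)$ along $\gamma$. The local Gaussian lower bound for $K_\Omega$ shows that $l$ is bounded above along $\gamma$ as $\tau\to0$, so we may integrate from $0$.
\end{proof}

\section{\bf Pseudolocality}

By Lemma~\ref{LSI}(a), Theorem~\ref{T2} is a special case of the next statement. The point selection in its proof is Perelman's \cite[Section~10]{Per02}, see also \cite{KL08}, and the formulation in terms of $\mu$ is modelled on \cite{Wang20}. The new input is Theorem~\ref{local}.

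\begin{theorem}\label{PLmu}
For all $n\geq2$ and $\alpha>0$ there exist $\delta,\varepsilon>0$ such that \eqref{PL} holds for every Ricci flow which satisfies {\rm(H1)} and
\begin{align}\label{muhyp}
\mu(B_0(x_0,r),g(0),\tau)\geq-\delta-\tau r^{-2},\qquad0<\tau\leq r^2 .
\end{align}
\end{theorem}
\begin{proof}
We may assume that $\alpha\leq1$ and $r=1$. Suppose that there is a sequence of counterexamples with $\delta\to0$ and $\varepsilon\to0$. We suppress its index.

(i) For $0<e\leq\varepsilon$ let $G(e)$ be the supremum of $|\Rm|-\alpha/t$ over the set
\begin{align*}
\{d\leq e,\ 0<t\leq\min\{T,e^2\}\}.
\end{align*}
By Lemma~\ref{proper}, the supremum is attained, and $G$ is continuous and bounded above. Since $G(\varepsilon)>\varepsilon^{-2}$, there is $e<\varepsilon$ with $G(e)=e^{-2}$. We replace $\varepsilon$ by $e$, and $T$ by $\min\{T,e^2\}$. Then \eqref{PL} holds, with equality at some point $(x_1,t_1)$.

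In particular $|\Rm|\leq2/t$ on $B_t(x_0,\sqrt t)$. Thus (H2) holds with $a=a(n)$, and (H3) holds once $\varepsilon$ is small. Theorem~\ref{local} on $[0,t]$ and \eqref{muhyp} give
\begin{align}\label{musmall}
\mu(B_t(x_0,1/8),g(t),\sigma)\geq-\delta-C\varepsilon^2,\qquad0<t\leq T,\quad0<\sigma\leq\varepsilon^2 .
\end{align}

(ii) Put $A:=\varepsilon^{-1/2}$. Given $(x_i,t_i)$, let $Q_i:=|\Rm|(x_i,t_i)$. If possible, choose $(x_{i+1},t_{i+1})$ with $0<t_{i+1}\leq t_i$ and
\begin{align*}
Q_{i+1}>\max\{4Q_i,\alpha/t_{i+1}\},\qquad d(x_{i+1},t_{i+1})\leq d(x_i,t_i)+AQ_i^{-1/2}.
\end{align*}
Since $Q_i\geq4^{i-1}\varepsilon^{-2}$, all these points lie in the compact set $\{d\leq(2A+1)\varepsilon\}$. The process therefore stops at a point $(\bar x,\bar t)$. Let $Q$ and $\bar d$ be the values of $|\Rm|$ and $d$ there. We have $Q\geq\max\{\varepsilon^{-2},\alpha/\bar t\}$. For $t$ in the interval $\bar I:=[\bar t-\alpha/(2Q),\bar t]$ it follows that $t\geq\bar t/2$ and $\alpha/t\leq2Q$. Hence
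\begin{align*}
|\Rm|\leq4Q\quad\text{ on }\ \{t\in\bar I,\ d\leq\bar d+AQ^{-1/2}\}\subset\{d<1/8\}.
\end{align*}
While $(x,t)$ is in this set, Lemma~\ref{dist}(b) shows that $d(x,t)$ grows at rate at most $C\sqrt Q$ as $t$ decreases. Its total growth on $\bar I$ is at most $CQ^{-1/2}$. For large $A$ the set thus contains $B_{\bar t}(\bar x,\frac12AQ^{-1/2})\times\bar I$.

(iii) Consider the rescaled flows $Qg(\bar t+t/Q)$ on these balls, based at $\bar x$. By \eqref{musmall} and Lemma~\ref{LSI}(b), the unit ball about $\bar x$ at time $0$ has volume bounded below. By \cite{CGT82}, so is the injectivity radius at $\bar x$. Shi's local estimates and Hamilton's compactness theorem, in the local form of \cite[Appendix~E]{KL08}, give a subsequential limit $(\M_\infty,g_\infty(t),x_\infty)$, $t\in[-\alpha/4,0]$. This is a complete Ricci flow with
\begin{align*}
|\Rm|\leq4,\qquad|\Rm|(x_\infty,0)=1 .
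\end{align*}
Compactly supported test functions can be transplanted to the approximating flows. So \eqref{musmall} implies that $\mu(\M_\infty,g_\infty(t),\sigma)\geq0$ for all $t$ and all $\sigma\leq1$.

(iv) On the limit put $\tau:=-t$, $u=e^{-f}:=K(x_\infty,0;\cdot,t)$ and $v:=v[u,\tau]$. By Theorem~\ref{T3}(b), $\int u=1$ and $v\leq0$. Lemma~\ref{cut}, applied to cut-off functions which increase to one and whose gradients tend uniformly to zero, gives $\int v\geq0$. Hence $v=0$, and \eqref{Per} yields $\Ric+\nabla^2f=g_\infty/2\tau$.

It follows that $\partial_t(g_\infty/\tau)$ is the Lie derivative of $g_\infty/\tau$ along $\nabla f$. On compact subintervals of $[-\alpha/4,0)$ the Hessian of $f$ is bounded, so $\nabla f$ grows at most linearly and can be integrated. The metrics $g_\infty(t)/\tau$ are therefore mutually isometric, and $\tau\sup|\Rm|(\cdot,t)$ does not depend on $t$. It is at most $4\tau$, so it vanishes. This contradicts $|\Rm|(x_\infty,0)=1$.
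\end{proof}

\begin{remark}
The relative compactness of $B_t(x_0,r)$ at positive times cannot be omitted, as an example of P.~Topping shows, see \cite{Top14}. Cap off a flat cylinder of length $4$ and small circumference to a two-sphere of small area. Its Ricci flow shrinks to a round point in a time proportional to the area. Pulling this flow back by a local isometry from a Euclidean disc into the cylinder gives a Ricci flow with flat initial metric whose curvature blows up arbitrarily soon.
\end{remark}

\section{\bf Strong Uniqueness}

We use two known results. The first is the theorem of Chen and Zhu \cite{CZ06}: two complete Ricci flows of bounded curvature with the same initial metric coincide. The second is the following local estimate.

\begin{lem}[{\cite[Theorem~3.1]{Chen09}}]\label{Chen}
Suppose that {\rm(H1)} holds, that $|\Rm|\leq r^{-2}$ on $B_0(x_0,r)$ at time $0$, and that $|\Rm|\leq k/t$ on $B_t(x_0,r)$ for all $t\in(0,T]$, where $k\geq1$. Then $|\Rm|(x_0,t)\leq e^{Ck}r^{-2}$ on $[0,T]$.
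\end{lem}

The next theorem contains Theorem~\ref{T1}. Its second case uses the validity of Theorem~\ref{T2} on incomplete manifolds.

\begin{theorem}\label{unique}
Let $g(t)$, $t\in[0,T]$, be a complete solution of \eqref{RF}, where $g_0$ has bounded curvature. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] some Riemannian covering of $(\M,g_0)$ has positive injectivity radius;
\item[(b)] $g(t)\geq cg_0$ on $\M\times[0,T]$ for some $c\in(0,1]$.
\end{itemize}
Then $g=\bar g$ on $[0,T]\cap[0,T(g_0))$.
\end{theorem}
\begin{proof}
In case (a) we lift both flows to the covering. Suppose that they agree on $[0,t_1]$, where $t_1<\min\{T,T(g_0)\}$. Then $g(t_1)$ has bounded curvature and is uniformly equivalent to $g_0$. So the hypotheses hold with $t_1$ as initial time; in case (a) this uses \cite{CGT82}. By continuity, it is thus enough to prove agreement for a short time.

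Let $\delta,\varepsilon$ be given by Theorem~\ref{T2} for $\alpha=1$, and let $\exp_x$ be the exponential map of $g_0$. By the Rauch comparison theorem there is $r_1>0$, independent of $x$, such that on $B(0,r_1)\subset T_x\M$ the tensor $\exp_x^*g_0$ is a metric, uniformly as close to the Euclidean one as we wish. For small $r_1$ it satisfies the assumptions at time $0$ in Theorem~\ref{T2}, for all $r\leq r_1$.

In case (a), take $r\leq r_1$ smaller than the injectivity radius and apply Theorem~\ref{T2} to $g(t)$ with base point $x$. The balls are relatively compact by completeness. In case (b), take $r:=\sqrt c\,r_1/2$ and apply the theorem to $\exp_x^*g(t)$ on $B(0,r_1)$. Here $B_t(0,r)\subset B(0,r_1/2)$.

In either case $|\Rm|\leq2/t$ on all of $\M$ for $0<t\leq\min\{T,(\varepsilon r)^2\}$. By Lemma~\ref{Chen} the curvature is bounded on this interval, and \cite{CZ06} gives $g=\bar g$ there.
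\end{proof}

For a complete flow of bounded curvature, $t\mapsto g(x,t)$ is real analytic at interior times, by \cite{Kot15}; compare \cite[Section~4]{Shao15}. We can now drop the assumption on the solution.

\begin{cor}
Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow whose initial metric has bounded curvature and positive injectivity radius, for instance a uniformly regular metric. Then $t\mapsto g(x,t)$ is real analytic on $(0,\min\{T,T(g_0)\})$ for every $x\in\M$.
\end{cor}

\begin{rmk}
(a) Theorem~\ref{unique}(a) applies to every complete manifold of bounded nonpositive sectional curvature, however collapsed.

(b) Some initial metrics of unbounded curvature can also be treated. If \eqref{muhyp}, with the constant $\delta$ belonging to $\alpha=1$, holds at every point with the same $r$, then all complete solutions satisfy $|\Rm|\leq2/t$ for $t\leq(\varepsilon r)^2$. By the preprint \cite{Lee25}, complete solutions with such a bound and the same initial metric coincide.

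(c) I do not know whether bounded curvature of $g_0$ alone implies strong uniqueness.
\end{rmk}

\section{\bf Non-collapsing and Shrinking Breathers}

A complete flow may exist when $g_0$ has unbounded curvature, or beyond the time $T(g_0)$. Theorem~\ref{T3} applies in these situations as well. We first deduce the analogue of \cite[Section~4]{Per02}.

\begin{theorem}
Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow. Suppose that $\Ric(g_0)\geq-k$ and that all unit balls of $g_0$ have volume at least $v_0>0$. Then there is $\kappa=\kappa(n,k,v_0,T)>0$ such that $\vol(B_t(x,r))\geq\kappa r^n$ whenever $r\leq1$ and $|\Rm|(\cdot,t)\leq r^{-2}$ on $B_t(x,r)$.
\end{theorem}
\begin{proof}
The assumptions imply the Sobolev inequality of Lemma~\ref{LSI}(c) for $g_0$, with $C_S=C_S(n,k,v_0)$, see \cite[Chapter~3]{Heb99}. Hence $\mu(\M,g_0,\tau)$ is bounded below for $\tau\leq1+T$. Now apply Theorem~\ref{T3}(a) and Lemma~\ref{LSI}(b).
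\end{proof}

A Ricci flow on $[t_1,t_2]$ is a \emph{shrinking breather} if $g(t_2)=\lambda\phi^*g(t_1)$ for some $\lambda\in(0,1)$ and some diffeomorphism $\phi$. Perelman \cite[Section~3]{Per02} shows that closed shrinking breathers are gradient solitons. L.~Cheng and Y.~Zhang \cite{CZ21} extend this to complete breathers whose Ricci curvature is bounded below. Like them, we extend the breather to an ancient flow and estimate reduced lengths along concatenated curves. Theorem~\ref{T3} replaces their curvature assumption.

\begin{theorem}\label{breather}
Let $g(t)$ be a complete shrinking breather. Then, after a translation of time, there is a smooth function $f$ such that $\Ric+\nabla^2f=g/(2|t|)$ for all $t$.
\end{theorem}
\begin{proof}
Translate time so that $t_2=\lambda t_1<0$, and extend $g$ to $t\in(-\infty,0)$ by the rule $g(\lambda t)=\lambda\phi^*g(t)$. The extension is smooth, since \eqref{RF} determines all time derivatives at the junctions. The map $\Phi(x,t):=(\phi(x),t/\lambda)$ is a parabolic dilation of this flow, so
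\begin{align}\label{scale}
K(\Phi z;\Phi z')=\lambda^{n/2}K(z;z')
\end{align}
for space-time points $z,z'$. Fix a point $p$ and a compact set $Z\ni p$ in $\M\times(-\infty,0)$. In this proof constants may depend on the flow, on $p$ and on $Z$.

(i) There are $c>0$ and $j_0$ such that
\begin{align}\label{Klow}
K(\Phi^{-j}z;z')\geq c,\qquad z,z'\in Z,\quad j\geq j_0 .
\end{align}
Indeed, fix $l$ such that $\Phi^lp$ is earlier, and $\Phi^{-l}p$ is later, than all of $Z$. For large $j$, join $z$ to $\Phi^jz'$ by a curve running backwards in time through $\Phi^lp,\Phi^{l+1}p,\dots,\Phi^{j-l}p$. Its pieces can be taken to be images, under distinct powers $\Phi^i$ with $0\leq i\leq j$, of curves of bounded speed in a fixed compact set. Since $\tau\leq|t|$, such a piece contributes at most $C\lambda^{-i/2}$ to the integral in Corollary~\ref{lower}. The whole integral is at most $C\lambda^{-j/2}$, and the elapsed time is comparable to $\lambda^{-j}$. Thus $K(z;\Phi^jz')\geq c\lambda^{jn/2}$, which is \eqref{Klow} by \eqref{scale}.

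(ii) Put $u_j:=K(\Phi^{-j}p;\cdot)$. Let $v_j$ and $D_j$ be the quantities in \eqref{Per} for $u_j$, with $\tau$ measured from the time of $\Phi^{-j}p$. This time tends to $0$. The $u_j$ have integral one, so for large $j$ they are bounded with all derivatives on each compact set. They are bounded below there by \eqref{Klow}. Hence $|v_j(p)|\leq C$, and a subsequence of $(u_j)$ converges locally smoothly to a positive function $e^{-f}$.

(iii) By Theorem~\ref{T3}(b) and \eqref{Per}, $-v_j$ is a nonnegative solution of the conjugate heat equation with source $D_j\geq0$. The maximum principle on compact domains and monotone convergence give
\begin{align*}
\iint K(z;p)D_j(z)\,dz\leq-v_j(p)\leq C ,
\end{align*}
where $dz$ is the space-time measure and $z$ ranges over all times between those of $p$ and $\Phi^{-j}p$. After enlarging $j_0$, this region contains the sets $\Phi^{-i}Z$ for $j_0\leq i\leq j-j_0$. These have bounded overlap, and $K(\cdot;p)\geq c$ on them by \eqref{Klow}. By scaling, $\iint_{\Phi^{-i}Z}D_j=\iint_ZD_{j-i}$. Letting $j\to\infty$, we obtain
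\begin{align*}
\sum_{i\geq j_0}\iint_ZD_i<\infty .
\end{align*}
Hence $\iint_ZD_i\to0$. As $Z$ is arbitrary, the limit in (ii) satisfies $\Ric+\nabla^2f=g/(2|t|)$.
\end{proof}

\begin{remark}
A complete metric with $\Ric+\frac12\L_Xg=\frac12g$, where $\L_X$ is the Lie derivative along a complete vector field $X$, generates a shrinking breather. By Theorem~\ref{breather} it is a gradient shrinking soliton. For bounded curvature this is a theorem of A.~Naber \cite{Nab10}.
\end{remark}

\end{document}
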